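\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\uu}{\mathbf u}
\newcommand{\ff}{\mathbf f}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sfs}{\mathsf s}
\newcommand{\kk}{\mathfrak k}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
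\newcommand{\lam}{\lambda}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}

\title[Complete loss of regularity for 3D Euler]{Complete Loss of Sobolev Regularity for 3D Incompressible Euler with Smooth Data, and Quasi-Anomalous Dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth, compactly supported, axisymmetric velocity on $\R^3$ whose solution to the unforced Euler equations is smooth and bounded for $t<1$, but does not belong to $L^1(0,1;W^{s,1}_{\rm loc})$ for any $s>0$. A singularity arising from smooth data can therefore cross Onsager's threshold $\frac13$, and can destroy every positive order of regularity, even after averaging in space and time. For the Navier--Stokes equations, we obtain solutions whose total energy dissipation on $[0,1]$ is larger than every positive power of the viscosity $\nu$. Their data converge in $C^\infty$, and their forces are smaller than every power of $\nu$ in every spatial Sobolev norm. The proof attaches to a blowup cascade a sequence of waves whose displacement is far larger than their wavelength. These waves fall outside the one-sided bound on the pressure Hessian that underlies earlier unforced cascades. We replace that bound by a space-time estimate in which the shear of a wave controls its pressure.
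\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the equations of an incompressible fluid in $\R^3$,
\begin{equation}\label{eq:NS}
\pa_t\uu+\uu\cdot\na\uu+\na p=\nu\Delta\uu+\ff,\qquad \dv\uu=0 .
\end{equation}
The Euler equations are the case $\nu=0$, $\ff=0$. Much of the interest in their singularities comes from turbulence. Onsager \cite{Ons} proposed that an inviscid flow can send energy to arbitrarily small scales in finite time, and that this is why the viscous dissipation remains large when $\nu$ is small.

Elgindi \cite{Elg} constructed Euler singularities with $C^{1,\alpha}$ velocity for small $\alpha$. For axisymmetric flow without swirl, the sharp range $\alpha<\frac13$ was reached by Shkoller \cite{Shk}, Chen \cite{Chen}, and Shao--Wei--Zhang--Zhang \cite{SWZZ}. Chen and Hou \cite{CH} proved blowup from smooth data in the presence of a boundary. Elgindi and Pasqualotto \cite{EP} obtained $C^{1,\alpha}$ blowup away from the axis from the centrifugal instability.

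A different line of work adds finer and finer layers, each amplified by the previous ones. It was initiated by C\'ordoba, Mart\'inez-Zoroa and their coauthors \cite{CMZ,CLM}, and it led Alp\"oge and Buckmaster \cite{AB} to blowup with a smooth force. OpenAI \cite{OAI} proved blowup for the unforced equations from smooth data; see also \cite{ABC}. Very recently, smooth unforced blowup was obtained in the axisymmetric class, by Shao--Wei--Zhang \cite{SWZ} on $\R^3$ and in \cite{Cyl} on a cylinder. This goes well beyond the threshold of \cite{Chen}, where the addition of swirl was proposed as the next step.

\subsection{Motivation}
These theorems assert that $\|\na\uu\|_{L^\infty}$ becomes unbounded. Onsager's proposal needs much more. Energy is conserved whenever $\uu\in L^3_tB^{s}_{3,\infty}$ with $s>\frac13$ \cite{CET}, so the singularities relevant to turbulence must be rough in an averaged sense.

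\begin{ques}\label{q1}
Can a smooth Euler solution leave $L^3_tB^{1/3}_{3,\infty}$ at its first singular time? Does any positive order of regularity have to survive?
\end{ques}

The viscous counterpart concerns $\mathcal D_\nu=\nu\int_0^1\|\na\uu^\nu\|_{L^2}^2\,dt$. If the data and forces converge in $C^\infty$ and the limiting Euler solution is smooth on $[0,1]$, then $\mathcal D_\nu=O(\nu)$. Drivas and Eyink \cite{DE} showed that a decay of $\mathcal D_\nu$ slower than every power of $\nu$ already rules out uniform bounds above Onsager's threshold. We call such dissipation \emph{quasi-anomalous}. The examples of large dissipation known to us use data or forces that are not bounded in $C^\infty$; see for instance \cite{JY,BDL}.

\begin{ques}\label{q2}
Can the dissipation be quasi-anomalous on a fixed time interval when the data and the forces converge in $C^\infty$?
\end{ques}

\subsection{Main result}
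We answer both questions. Let $(r,\varphi,z)$ be cylindrical coordinates and let $B_2$ be the ball of radius $2$.

\begin{thm}\label{thm:euler}
There is an axisymmetric $\Gamma_{\rm in}\in C_c^\infty(\R^3)$, supported away from the axis, with the following property. The solution of the unforced Euler equations with initial velocity $\uu_0=r^{-1}\Gamma_{\rm in}e_\varphi$ belongs to $C([0,1);H^\infty)$, is bounded on $[0,1)\times\R^3$, and satisfies
\begin{equation}\label{eq:loss}
\int_0^1\|\uu(t)\|_{W^{s,1}(B_2)}\,dt=\infty\qquad\text{for every } s>0 .
\end{equation}
\end{thm}

It follows that $\uu$ lies in none of the spaces $L^1_tH^s$, $L^1_tC^s$, $L^1_tB^s_{p,\infty}$ with $s>0$ and $1\le p\le\infty$. The exponent is sharp, since the $L^2$ norm is conserved.

\begin{thm}\label{thm:NS}
Let $\uu_0$ be as in Theorem \ref{thm:euler}. For all small $\nu>0$ there are uniformly bounded solutions $\uu^\nu\in C^1([0,1];H^\infty)$ of \eqref{eq:NS}, with data $\uu_0^\nu\in C_c^\infty$ and forces $\ff^\nu$, such that for every $s>0$, as $\nu\to0$,
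\begin{equation}\label{eq:diss}
\|\uu_0^\nu-\uu_0\|_{H^s}\to0,\qquad \sup_{0\le t\le1}\|\ff^\nu(t)\|_{H^s}=o(\nu^s),\qquad \nu^{-s}\mathcal D_\nu\to\infty .
\end{equation}
Moreover, $\int_0^1\|\uu^\nu\|_{W^{s,1}(B_2)}dt\to\infty$ for every $s>0$.
\end{thm}

\begin{remark}[\bf Fixed data]
The solutions $\uu^\nu$ are bounded in every $H^s$ on $[0,\frac12]$. Adding $\uu_0-\uu_0^\nu$ times a cutoff in time, one can take the data equal to $\uu_0$, with forces that tend to zero in every $H^s$. In particular, a Kolmogorov-type bound in $L^2_tH^s$, uniform in $\nu$, such as the one assumed in \cite{CG}, does not follow from smoothness of the data and the forces, however small $s$ is.
\end{remark}

\begin{remark}[\bf What is not proved]
We do not prove that $\liminf\mathcal D_\nu>0$, or that the Euler solution loses energy at $t=1$. The forces in Theorem \ref{thm:NS} are not zero. No stability is claimed.
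\end{remark}

\paragraph{\bf Mechanism: long thin fingers}
Where the angular momentum decreases steeply in $r$, radial jets of every width $\e$ grow at the same large rate. A blowup cascade produces such regions, with unbounded rates. In each of them we grow a family of jets, which we call \emph{fingers}, until their displacement is $\eta=\e^{o(1)}$. The swirl then oscillates with amplitude $\e^{o(1)}$ at scale $\e$, on a space-time set of measure $\e^{o(1)}$. This gives \eqref{eq:loss}, and it gives \eqref{eq:diss} when $\nu\approx\e^2$.

\smallskip
\paragraph{\bf Key ingredients}
There are two new ingredients.
\begin{itemize}
\item A Lagrangian expansion to all orders for waves with $\eta\gg\e$ (Section \ref{sec:wave}). It separates a mean map from a fluctuation, in the spirit of \cite{AM}. Related expansions appear in \cite{HL,Che}.
\item Coercivity of the action in the presence of fingers (Lemma \ref{lem:key}). The pressure Hessian of the fingers has both signs and can be as large as $\e^{-1+o(1)}$. We show that it is proportional to their shear, and that such a term is small after integration by parts in space and time.
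\end{itemize}
The rest adapts known ideas. The two-point problem in time, its coercivity under an upper bound on the pressure Hessian (see also \cite{Bre}), and the asymmetric wave profile are from \cite{OAI}. Prescribed terminal positions with prescribed initial velocity are used in \cite{SWZ,Cyl}. Returning the vorticity and the tilt of a layer to zero is from \cite{CLM,AB}, where a force is available; we use two auxiliary waves instead. Smooth axisymmetric blowup itself is due to \cite{SWZ,Cyl}. We need a cascade with specific quantitative properties, so we give our own short construction and use no theorem from these papers.

\subsection{Further questions}
The main remaining problem is to replace $\nu^{o(1)}$ by a positive constant. That would require each step of a cascade to pass on almost all of its energy. It would also be interesting to remove the force in Theorem \ref{thm:NS}.

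\subsection{Organization}
Section \ref{sec:setup} contains the setup and an outline. Section \ref{sec:end} solves the endpoint problem near an approximate solution. Section \ref{sec:wave} constructs the waves, and Section \ref{sec:coer} shows that they preserve coercivity. Theorem \ref{thm:euler} is proved in Section \ref{sec:cascade} and Theorem \ref{thm:NS} in Section \ref{sec:NS}.

\section{The endpoint problem and proof ideas}\label{sec:setup}

\subsection{Axisymmetric flow in Lagrangian form}
A map or vector field is \emph{symmetric} if it commutes with the rotations about the axis and the reflections in planes containing it. Fix a smooth function $W(r)$ on $\R^3$ equal to $-1/(2r^2)$ for $r\ge\frac12$. Write $\uu=\mathbf v+r^{-1}\Gamma e_\varphi$ with $\mathbf v$ symmetric. If $\Gamma$ is supported in $r>\frac12$, then \eqref{eq:NS} with $\ff=0$ reads
\begin{equation}\label{eq:axi}
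(\pa_t+\mathbf v\cdot\na)\mathbf v+\na p=\Gamma^2\na W+\nu\Delta\mathbf v,\quad
(\pa_t+\mathbf v\cdot\na)\Gamma=\nu\big(\Delta-\tfrac2r\pa_r\big)\Gamma,\quad \dv\mathbf v=0 .
\end{equation}
We take $\nu=0$ until Section \ref{sec:NS}.

Fix an axisymmetric $\Gamma_0\in C_c^\infty(\{\frac34<r<\frac54\})$ with $0\le\Gamma_0\le1$, and put $g=\Gamma_0^2$. We consider maps $X(t,a)$, $t\in[-1,1]$, $a\in\R^3$. \emph{All maps and Lagrangian vector fields are symmetric and even in $t$.} We do not require $X(0)=\id$. Let $\PP$ be the Leray projection and $\QQ=I-\PP$. Put
\[
F=\na X,\qquad B=X_{tt}-g\,\na W(X),\qquad S[X]=\int_0^1\adj\big(I+\vartheta(F-I)\big)(X-\id)\,d\vartheta .
\]
The Piola identity gives $\dv S[X]=\det F-1$. Define
\begin{equation}\label{eq:F}
\cF(X)=\PP(F^TB)+\QQ\,\pa_t^2S[X].
\end{equation}
We call $X$ a \emph{solution} if $X-\id\in C^2([-1,1];H^\infty)$, $\cF(X)=0$ and $\det F(1)=1$. Then $\det F\equiv1$, each $X(t)$ is a diffeomorphism, and $B=-\na p\circ X$ for some $p$. Hence $\mathbf v=X_t\circ X^{-1}$ and $\Gamma=\Gamma_0\circ X^{-1}$ solve \eqref{eq:axi}, and $\mathbf v(0)=0$.

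The linearization involves the matrix $H$ defined by
\begin{equation}\label{eq:H}
H^T=\big(\na W(X)\otimes\na g-F_{tt}\big)F^{-1}=-\na B\,F^{-1}-g\,\na^2W(X).
\end{equation}
The antisymmetric part of $F^THF$ is given by the curl of $F^TB$. For a solution, $H=(\na^2p-\Gamma^2\na^2W)\circ X$ is a symmetric matrix. A \emph{variation} of $X$ is a field $w=Fw_0$ with $w_0\in H^1_0((-1,1);L^2)$ and $\dv w_0=0$. At each label,
\begin{equation}\label{eq:poin}
\int_{-1}^1|w|^2dt\le\frac4{\pi^2}\int_{-1}^1|w_t|^2dt .
\end{equation}

\subsection{Size, margin and level}
Fix a label $a_*$ on the circle $r=1$, $z=0$. Let $N_K$ be the set of points within distance $1/K$ of this circle. The exponents $c_s,d_s$ below are absolute constants, fixed in the proof of Proposition \ref{prop:add}.

\begin{defn}\label{def:main}
A solution has \emph{size} $K$ if $X(1)=\id$ outside $B_2$ and, for all integers $s\ge0$,
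\[
\|X-\id\|_{C^2H^s}\le K^{c_s},\qquad \|X(1)-\id\|_{C^s}+\|\Gamma_0\|_{H^s}\le K^{d_s}.
\]
A map has \emph{margin} $h\ge0$ (relative to $K$) if $H\le h$ on $N_K$ and every variation satisfies
\[
\iint_{N_K^c}w\cdot Hw\,da\,dt\le h\iint_{N_K^c}|w_t|^2\,da\,dt .
\]
\end{defn}
By \eqref{eq:poin}, a margin $h\le\frac34$ implies the coercivity estimate
\begin{equation}\label{eq:coer}
\iint_{\R^3}\big(|w_t|^2-w\cdot Hw\big)\ge\frac14\iint_{\R^3}|w_t|^2\qquad\text{for all variations } w.
\end{equation}

At $a_*$ we identify $F$ with its $2\times2$ block in the basis $(e_1,e_2)=(e_z,e_r)$. For a large number $A$, put
\begin{equation}\label{eq:par}
M=A^{1/100},\qquad \delta=A^{-1/10}=M^{-10},\qquad \tau=A^{-2/5}.
\end{equation}

\begin{defn}\label{def:level}
Let $X$ be a solution with $|X-\id|+|X_t|\le\frac1{10}$. At $a_*$, put $G(t)=F(t)F(1)^{-1}$ and $\mathbf g=|\na W(X(1))|\,F(1)^{-T}\na g$. We say that $X$ has \emph{level} $A$ if $|F(1)|\le A^2$, $|\mathbf g+Ae_2|\le\delta A$, and
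\[
|G-I|+A^{-1/2}|G_t|+A^{-1}|G_{tt}|\le\delta\quad\text{on }[1-\tau,1].
\]
\end{defn}
Near $a_*$, such a flow is almost at rest and is unstable with rate $\sqrt A$, for $M^{10}$ growth times. By \eqref{eq:H},
\begin{equation}\label{eq:Hlevel}
H(t,a_*)=-A\,e_2\otimes e_2+O(\delta A)\quad\text{on }[1-\tau,1].
\end{equation}

\subsection{The amplitude equation}
Let $\bar X$ be a solution of size $K$ and margin at most $\frac12$. Let $(x,y)$ be affine functions of $(z,r^2/2)$ that vanish at $a_*$, with Jacobian $\pm1$ and coefficients bounded by $K$. The volume element is $dx\,dy\,d\varphi$. Put
\[
v=\pa_x,\qquad n=\na y,\qquad \zeta=\bar F^{-T}n,\qquad e=\bar Fv/|\bar Fv| ,
\]
so that $n\cdot v=\zeta\cdot e=0$. For a scalar $\xi(t)$ and $w=\xi\bar Fv$, formula \eqref{eq:H} gives
\begin{equation}\label{eq:jac}
w_{tt}+\bar H^Tw=\xi_{tt}\bar Fv+2\xi_t\bar F_tv+\xi\,(v\cdot\na g)\na W(\bar X).
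\end{equation}
The scalar product with $\bar Fv$ is the usual short-wave operator \cite{FV,LH},
\begin{equation}\label{eq:L}
\cL\xi=(|\bar Fv|^2\xi_t)_t+(v\cdot\na g)(\na W\cdot\bar Fv)\,\xi=|\bar Fv|\,(\pa_t^2-V)(|\bar Fv|\xi),\qquad V=|e_t|^2-e\cdot\bar He .
\end{equation}
On $N_K$ we have $V\ge-\frac12$. Let $\lam(t,a)$ be the even solution of $\cL\lam=0$ with $\lam(1)=1$, and put
\begin{equation}\label{eq:k}
\kk=2\lam_t\,\zeta\cdot\bar F_tv+\lam\,(v\cdot\na g)(\na W\cdot\zeta).
\end{equation}

\begin{lem}\label{lem:ode}
The following statements hold, and use only $V\ge-1$ and polynomial bounds in $K$ on the coefficients.

\emph{(a)} Suppose that $V\ge\gamma^2$ on an interval $\mathcal I\subset[0,1]$, with $1\le\gamma\le K$. Let $\rho(t)=\exp(-\gamma\,|\mathcal I\cap[|t|,1]|)$. Then $\cL$ is invertible with zero data at $\pm1$, and $\sup|\pa_t^i\xi|/\rho\le K^C\sup|\cL\xi|/\rho$ for $i\le2$. The same holds for derivatives in $a$, and $|\pa_t^i\pa_a^\alpha\lam|\le K^{C_\alpha}\rho$.

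\emph{(b)} We have $\lam>0$ and $\pa_t\log(|\bar Fv|\lam)\ge-2$ on $[0,1]$. Also $|\pa_t^i\lam(t)|\le K^C\lam(t')$ for $0\le t\le t'$ and $i\le 2$. The function $\lam_t/\lam$ and its derivatives with respect to the coefficients are bounded by powers of $K$.

\emph{(c)} Write $\cL\lam=0$ as $(\sP\lam_t)_t=\sQ\lam$. Suppose that, on some interval, $\sP$ and $\sQ$ equal positive constants $\sP_0,\sQ_0$ up to relative errors $o(1)$. Let $\mu_0=(\sQ_0/\sP_0)^{1/2}$. If $\lam_t/\lam\ge-o(\mu_0)$ at the left endpoint, then $\lam_t/\lam=\mu_0(1+o(1))$ at distances $\gg1/\mu_0$ from it.
\end{lem}

\begin{proof}
For $\mathfrak b=|\bar Fv|\xi$ vanishing at $\pm1$,
\[
\int|(\mathfrak b/\rho)_t|^2+\big(V-(\rho_t/\rho)^2\big)(\mathfrak b/\rho)^2=-\int\rho^{-2}\,\mathfrak b\,(\pa_t^2-V)\mathfrak b .
\]
Since $V-(\rho_t/\rho)^2\ge-1$, \eqref{eq:poin} bounds $\mathfrak b/\rho$ in $H^1$. The equation and interpolation on intervals of length $1/K$ bound the time derivatives. For derivatives in $a$, differentiate the equation. For $\lam$, first subtract a cutoff supported within $1/K$ of $\pm1$. This proves (a).

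For (b), start from the even solution $\mathfrak b$ with $\mathfrak b(0)=1$. Its logarithmic derivative solves $\varkappa_t=V-\varkappa^2$ with $\varkappa(0)=0$, so $-\tan t\le\varkappa\le K^C$. Hence $0<\mathfrak b(t)\le \exp(2)\,\mathfrak b(t')$. A change $\dot V$ of the potential changes $\varkappa$ to first order by $\mathfrak b(t)^{-2}\int_0^t\dot V\mathfrak b^2$, and higher derivatives are estimated in the same way. For (c), $\kappa=\sP\lam_t/\lam$ solves $\kappa_t=\sQ-\kappa^2/\sP$. Compare with the $\tanh$ and $\coth$ solutions for constant coefficients.
\end{proof}

\subsection{Outline of proofs}
We build a sequence of solutions on the same interval $[-1,1]$. Each is obtained from the previous one by composing the terminal map $X(1)$ with an explicit oscillation.

\emph{Step 1. One wave.} Backward in time the oscillation decays like $\rho$, and it becomes smaller than any power of its wavelength. Only a small, slowly varying mean flow reaches $t=0$. This is why the initial data converge in $C^\infty$.

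\emph{Step 2. Coercivity.} To correct an approximate solution with only polynomial losses, we need \eqref{eq:coer}. We check it for two kinds of waves, spikes and fingers.

\emph{Step 3. The cascade.} At level $A$ we add one family of fingers next to $a_*$, and then three spikes at $a_*$. The spikes produce a solution of level $A^{81}$. The fingers play no part in this and are left behind.

\subsection{Notations}
We write $C^iH^s=C^i([-1,1];H^s(\R^3))$, $(\na X)_{ij}=\pa_jX_i$ and $(a\otimes b)c=(b\cdot c)a$. Inequalities between matrices refer to quadratic forms. A bar marks the solution to which a wave is added. The letter $K$ denotes its size, $k=1/\e$ is the frequency of the wave, and $\eta$ is the size of the displacement.

\section{Estimates for the endpoint problem}\label{sec:end}

In this section $\Lambda$ is a large number. Define
\[
L_Xw=\PP\big(F^T(w_{tt}+Hw)\big)+\QQ\,\pa_t^2(F^{-1}w),\qquad w(\pm1)=0 .
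\]

\begin{lem}[\bf Linear problem]\label{lem:lin}
Suppose that $\det F\ge\frac12$, that \eqref{eq:coer} holds, and that $\|X-\id\|_{C^2H^{s+6}}+\|g\|_{W^{s+6,\infty}}\le\Lambda$. Then $L_X:C^2H^s\to C^0H^s$ is invertible, and $\|L_X^{-1}\|\le\Lambda^{C_s}$.
\end{lem}

\begin{proof}
Write $w=Fw_0$. The $\QQ$ part of the equation determines $\QQ w_0$ by two integrations in time. After subtracting it, we may assume $\dv w_0=0$. By \eqref{eq:coer} and the Lax--Milgram lemma there is a unique $w_0\in H^1_0L^2$, with a polynomial bound. The operator $\PP F^TF$ is invertible on divergence-free fields, again with a polynomial bound, so the equation gives $w_0\in C^2L^2$.

For $s\ge1$, apply $(1-\Delta)^{s/2}(1-\iota\Delta)^{-s/2}$, which preserves symmetry and commutes with $\PP$. Its commutators with the coefficients have order $s-1$, uniformly as $\iota\to0$. The claim follows by induction on $s$.
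\end{proof}

\begin{lem}[\bf Exact correction]\label{lem:corr}
There is an absolute constant $C_*$ with the following property. Let $X^a-\id\in C^2H^\infty$. Suppose that $\det\na X^a(1)=1$, that $X^a$ satisfies \eqref{eq:coer}, and that
\[
\|X^a-\id\|_{C^2H^{10}}+\|g\|_{W^{10,\infty}}\le\Lambda,\qquad \mathcal E:=\|\cF(X^a)\|_{C^0H^5}\le\Lambda^{-3C_*}.
\]
Then there is a solution $X$, depending continuously on $X^a$, with $X(1)=X^a(1)$ and $\|X-X^a\|_{C^2H^4}\le\Lambda^{C_*}\mathcal E$. For all $s$, with absolute constants $C_s$,
\begin{equation}\label{eq:reg}
\|X-\id\|_{C^2H^s}\le\big(\Lambda+\|X(1)-\id\|_{H^{s+4}}+\|g\|_{H^{s+4}}\big)^{C_s}.
\end{equation}
\end{lem}

\begin{proof}
As in \cite{EM}, the map $\cF$ loses no derivative. Put $Z=X-\id$ and let $s\in\{3,4\}$. The field $\na Z^TB$ lies in $L^2$, and its curl $\sum_i\na B_i\times\na Z_i$ lies in $H^{s-1}$. Likewise $S[X]\in L^2$ and $\dv S[X]=\det F-1\in H^{s-1}$. So $\cF:\id+C^2H^s\to C^0H^s$ is smooth, and near $X^a$ its derivatives are bounded by powers of $\Lambda$. Using $\PP(\na w^TB)=-\PP(\na B^Tw)$ and \eqref{eq:H}, we find
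\[
D\cF(X)w=\PP\big(F^T(w_{tt}+Hw)\big)+\QQ\,\pa_t^2\big(\det F\cdot F^{-1}w\big).
\]
Since $\dv\cF=\pa_t^2\det F$, we have $\|\det\na X^a-1\|_{C^2H^4}\les\mathcal E$. Thus $D\cF(X^a)$ is a small perturbation of $L_{X^a}$, and it has a polynomially bounded inverse. The contraction
\[
w\mapsto w-D\cF(X^a)^{-1}\cF(X^a+w)
\]
in $C^2H^4$ gives $X=X^a+w$ and its continuous dependence. The operator $D\cF(X)$ has a polynomially bounded inverse for $s=3$.

For higher regularity, put $|Z|_j=\|Z\|_{C^2H^{3+j}}$, so that $|Z|_1\le2\Lambda$. The map $\cF$ commutes with simultaneous translations of $Z$, $g$ and $W$. For even $j\ge2$, the chain rule therefore writes $\Delta^{j/2}\cF(X)$ as $D\cF(X)\Delta^{j/2}Z$ plus bounded multilinear terms. These involve derivatives of $Z$ of order at most $j-1$ each and of total order at most $j$. Since $\Delta^{j/2}Z$ is symmetric, we may subtract its terminal value and invert $D\cF(X)$. We obtain
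\[
|Z|_j\le\big(\Lambda+\|Z(1)\|_{H^{j+3}}+\|g\|_{H^{j+3}}+|Z|_{\max(j-2,1)}\big)^{C_j}\,(1+|Z|_{j-1}).
\]
Now use $|Z|_{j-1}^2\les|Z|_{j-2}|Z|_j$ and induction to get \eqref{eq:reg}. The same computation applies to the iterates of the contraction, with constants that depend on all norms of $X^a$, and with the contraction factor in front of the top-order term. It shows that the iterates are bounded in every $C^2H^s$. So the norms above are finite, and the dependence on $X^a$ is continuous in all of them.
\end{proof}

\section{Waves with displacement larger than their wavelength}\label{sec:wave}

Let $\bar X$ be a solution of size $K$ and margin $h\le\frac12$. Fix an integer $q\ge4$. Throughout Sections \ref{sec:wave} and \ref{sec:coer}, $K$ is large depending on $q$ and on the order $N$ of the expansion, and
\[
\log k\ge(\log K)^3,\qquad \e=1/k,\qquad \eta\in\{\e,\ \e^{1/q}\}.
\]
In particular $\eta K^C$ is small for every fixed $C$. We assume the \emph{gain condition}: for some interval $\mathcal I\subset[0,1]$ and some $1\le\gamma\le K$,
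\begin{equation}\label{eq:gain}
V(t,a_*)\ge2\gamma^2\ \text{ on }\mathcal I,\qquad \gamma|\mathcal I|\ge(\log k)^2 .
\end{equation}

Let $\ell=K^{-c}$, where $c$ is a large absolute constant. Then the box $|x|,|y|\le5\ell$ lies in $N_K$. Any fixed finite list of quantities built from $\bar X$, such as $V$ and $\kk$, has size at most $K^{-2}/\ell$ and varies by at most $K^{-2}$ in the box. In particular Lemma \ref{lem:ode}(a) applies there. Let $\chi_0=\exp(1-1/(1-x^2-y^2))$ in the unit disc, and $\chi_0=0$ outside. A wave is specified by the coordinates $(x,y)$, an amplitude $R$, an envelope $\chi$, and a $2\pi$-periodic function $f(\theta)$ of mean zero.

\begin{itemize}
\item A \emph{spike} has $\eta=\e$, $0\le R\le K$, unit vectors $v,n$ at $a_*$, and $\chi=\chi_0(x/\ell,y/\ell)$. We take $f'(0)=1$, $-\ell\le f'\le1$ and $|f^{(s)}|\le C_s\ell^{-s}$. To obtain $f'$, subtract its mean from a bump of width $\ell$ and normalize.
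\item \emph{Fingers} have $\eta=\e^{1/q}$, $R=1$ and $\chi=\chi_0(x/\ell,y/\ell-3)$. Here $f\not\equiv0$ is a fixed function that is constant near $\theta=0$. The solution $\bar X$ has level $A\le K$, and the coordinates satisfy $\bar F(1,a_*)\pa_x=e_r$ and $\bar F(1,a_*)\pa_y\parallel e_z$.
\end{itemize}
For fingers, \eqref{eq:Hlevel} gives \eqref{eq:gain} with $\mathcal I=[1-\tau,1-\tau/2]$ and $\gamma=\sqrt A/2$, as long as $\log k\le M^4$. By Lemma \ref{lem:ode}(b),(c), in the box,
\begin{equation}\label{eq:rate}
\lam_t/\lam=\sqrt A\,(1+o(1))\quad\text{on }[1-\tau/2,1],\qquad\text{as }A\to\infty.
\end{equation}

\subsection{The ansatz}
A \emph{profile} is a function of $t$, position and a periodic variable $\theta$. It is always evaluated at $\theta=y/\e$ in the end. We write $\langle\phi\rangle$ for its mean in $\theta$, $\tilde\phi=\phi-\langle\phi\rangle$, and $\sD=\pa_\theta+\e\pa_y$.

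Let $\Psi(t,x,y,\theta)$ be a small profile of mean zero, supported in $\supp\chi$. The maps
\[
\Xi(x,y)=(x-\sD\Psi,\ y),\qquad \Xi'(x,y)=(x,\ y-\e\Psi_x)
\]
have the same Jacobian $J=1-\sD\Psi_x$. Extend them symmetrically to $\R^3$. Then $\Phi=\Xi'\circ\Xi^{-1}$ preserves volume. With a mean map $Y=\bar X+Z$ independent of $\theta$, put
\begin{equation}\label{eq:ansatz}
X^a=Y\circ\Phi=X^\flat\circ\Xi^{-1},\qquad X^\flat=Y\circ\Xi' .
\end{equation}
From now on $(x,y)$ denotes the \emph{mixed coordinates}, in which the particle with label $a$ sits at $\Xi^{-1}(a)$. The time derivative at a fixed label is
\[
D_t=\pa_t+U\pa_x,\qquad U=\sD\Psi_t/J .
\]
The one-form $B\cdot dX^a$ is the pullback under $\Xi^{-1}$ of
\[
\beta=(\na X^\flat)^T\big(D_t^2X^\flat-(g\circ\Xi)\na W(X^\flat)\big).
\]
The point of these coordinates is that the profiles $U$, $\na X^\flat$ and $\beta$ contain no negative power of $\e$. Let $\beta_{(x)},\beta_{(y)}$ be the components of $\beta$ along $dx,dy$. Define the residuals
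\[
\mathsf M=\PP\langle\beta\rangle+\QQ\,\pa_t^2S[Y],\qquad \mathsf C=\sD\tilde\beta_{(x)}-\e\pa_x\tilde\beta_{(y)} .
\]

We write $\cO(\eta^j)$ for a quantity bounded by $\eta^jK^C$, where $C$ may depend on $N$ and on the number of derivatives taken. We write $\phi\in\mathcal A^j$ if $\langle\phi\rangle=\cO(\eta^j)$ in every $C^0H^s$, and $\tilde\phi$ is supported in $\supp\chi$ with all its derivatives in $(x,y,\theta)$ bounded by $\rho(t)\cO(\eta^j)$. For $Z$ and $\Psi$ we require the same of two time derivatives. Put $\Psi_0=\eta R\lam\chi\,\pa_\theta^{-1}f$. By Lemma \ref{lem:ode}(a), $\Psi_0\in\mathcal A^1$.

\begin{lem}[\bf Expansion to all orders]\label{lem:WKB}
For every $N$ there are $Z\in\mathcal A^2$ and $\Psi\in\Psi_0+\mathcal A^2$ such that $\mathsf M,\mathsf C\in\mathcal A^N$, and $Z=\Psi-\Psi_0=0$ at $t=\pm1$. Consequently
\begin{equation}\label{eq:res}
\|X^a-\id\|_{C^2H^s}\le k^{C_s},\qquad \|\cF(X^a)\|_{C^0H^5}\le k^{C}\eta^N
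\end{equation}
for $s\le2q+10$, with exponents $C_s,C$ independent of $N$ and $q$.

If $\e\in[0,\eta]$ is regarded as a free parameter, then $\pa_\e(Z,\Psi)\in\mathcal A^1$. At $\e=0$, the profile $\Psi_\theta$ is a smooth function of $(t,x,y)$ and $f(\theta)$, of size $\cO(\eta)$ together with its derivatives.
\end{lem}

\begin{proof}
The classes satisfy $\mathcal A^i\mathcal A^j\subset\mathcal A^{i+j}$. They are preserved by spatial differentiation and by smooth functions $\mathcal N$ that vanish at zero. Indeed, the oscillating part of $\mathcal N(\phi)$ is that of $\mathcal N(\phi)-\mathcal N(\langle\phi\rangle)$, which has the required support and carries the factor $\rho$. Compositions such as $Z\circ\Xi'$ are treated by Taylor's formula. The residuals contain at most two time derivatives of $(Z,\Psi)$.

Expand at $(Z,\Psi)=0$, where both residuals vanish. The terms of $\beta$ that are linear in $\Psi$ have mean zero, and those linear in $Z$ do not oscillate. At $\Psi=0$ we have $\mathsf M=\cF(Y)$. At $\e=0$, the part of $D_t^2X^\flat-(g\circ\Xi)\na W$ that is linear in $\Psi$ is \eqref{eq:jac} with $\xi=\Psi_\theta$. Hence
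\[
\mathsf M=L_{\bar X}Z+\mathcal R_1(Z,\Psi),\qquad \mathsf C=\pa_\theta^2\cL\Psi+\mathcal R_2(Z,\Psi),
\]
where each term of $\mathcal R_i$ is at least quadratic, or is linear with a factor $\e\le\eta$. So $\mathcal R_i$ maps $\mathcal A^1$ to $\mathcal A^2$. If two arguments in $\mathcal A^1$ differ by an element of $\mathcal A^j$, then the values differ by an element of $\mathcal A^{j+1}$. Starting from $(0,\Psi_0)$, iterate
\begin{equation}\label{eq:iter}
(Z,\Psi)\mapsto\big(-L_{\bar X}^{-1}\mathcal R_1,\ \Psi_0-\pa_\theta^{-2}\cL^{-1}\mathcal R_2\big)
\end{equation}
$N$ times. Both inverses preserve $\mathcal A^j$, by Lemmas \ref{lem:lin} and \ref{lem:ode}(a). Each step therefore gains a factor $\eta$.

The first bound in \eqref{eq:res} follows because $J\ge\frac12$ and each derivative costs a fixed power of $k$. After evaluation at $\theta=y/\e$, the field $\tilde\beta$ is supported in $B_2$, and its curl is $\e^{-1}\mathsf C$ times a fixed smooth field. By the Sobolev inequality, this bounds $\PP\tilde\beta$. So $\beta$ is a gradient up to $k^C\eta^N$, and the same is true of its pullback. Next, $\QQ S[Y]$ vanishes at $t=\pm1$, so it is $\cO(\eta^N)$ in $C^2H^s$. The Piola identity gives
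\begin{equation}\label{eq:det}
\det\na X^a-1=(\det\na Y-1)\circ\Phi=\dv\big((\na\Phi)^{-1}(\QQ S[Y])\circ\Phi\big),
\end{equation}
which bounds $\QQ S[X^a]$. This proves \eqref{eq:res}.

The bound on $\pa_\e$ follows by differentiating \eqref{eq:iter}. At $\e=0$, the profile $\beta$ depends on $\Psi$ only through $\Psi_\theta$ and its $(t,x)$ derivatives at the same value of $\theta$. The iteration replaces $\Psi_\theta$ by $\Psi_\theta-\cL^{-1}\tilde\beta_{(x)}$. This preserves the property of being a smooth function of $f(\theta)$.
\end{proof}

\subsection{The deformation gradient and the Hessian}
We take $N$ large depending on $q$. In the next lemma, $F$ and $H$ belong to $X^a$, and time derivatives are taken at a fixed label.

\begin{lem}\label{lem:hess}
Let $b=\e^{-1}\sD^2\Psi$. Then $F=\hat F(I+b\,v\otimes n)$, where $\hat F$ is a profile with $\hat F=\bar F+\cO(\eta)$ in $C^2_t$. Define $\hat\zeta$, $\hat\cL$ and $\hat\lam$ from $\hat F$ and $\na W(X^a)$ as in Section \ref{sec:setup}. Then
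\begin{gather}
H=\bar H-\hat\kk\,\frac{\hat\zeta\otimes\hat\zeta}{|\hat\zeta|^2}+\cO(\eta),\qquad \hat\kk=2b_t\,\hat\zeta\cdot\hat F_tv+b\,(v\cdot\na g)(\na W\cdot\hat\zeta),\label{eq:hess}\\
b=\e^{-1}\eta R\,\chi(x_1,y)f'(\theta)\,\hat\lam+\cO(\eta)\quad\text{in }C^2_t,\label{eq:b}
\end{gather}
where $x_1$ is the mixed coordinate of the particle at $t=1$. Outside $\supp\chi$ we have $b=0$.
\end{lem}

\begin{proof}
In the coordinates $(x,y)$,
\begin{equation}\label{eq:Xi}
(\na\Xi)^{-1}=\begin{pmatrix}J^{-1}&0\\0&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\end{equation}
Since $\na X^\flat=\bar F+\cO(\eta)$, this gives the factorization. Insert it in \eqref{eq:H} and use $n\cdot v=0$. The result is
\[
H^T=(\na W\otimes\na g-\hat F_{tt})\hat F^{-1}-\mathbf r\otimes\hat\zeta,\qquad \mathbf r=b_{tt}\hat Fv+2b_t\hat F_tv+b\,(v\cdot\na g)\na W .
\]
The first term is $\bar H+\cO(\eta)$. By \eqref{eq:res}, the antisymmetric part of $H$ is $\cO(\eta)$. So $\mathbf r$ is parallel to $\hat\zeta$ up to $\cO(\eta)$. Since $\mathbf r\cdot\hat\zeta=\hat\kk$, this proves \eqref{eq:hess}. It also gives $\hat\cL b=\mathbf r\cdot\hat Fv=\cO(\eta)$. The potential of $\hat\cL$ is at least $-1$, so Lemma \ref{lem:ode}(a) with $\rho=1$ gives $b=b(1)\hat\lam+\cO(\eta)$. Finally, $b(1)=\e^{-1}\sD^2\Psi_0(1)$, which gives \eqref{eq:b}.
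\end{proof}

Note that the errors in \eqref{eq:hess} and \eqref{eq:b} are small in absolute terms, although $b$ may be as large as $\eta/\e$.

\section{Coercivity estimates for the waves}\label{sec:coer}

\subsection{Spikes}
For a spike, $\eta=\e$, and Lemma \ref{lem:hess} gives
\begin{equation}\label{eq:spike}
F=\bar F(I+R\lam\chi f'\,v\otimes n)+\cO(\eta),\qquad H=\bar H-R\kk\,\chi f'\,\frac{\zeta\otimes\zeta}{|\zeta|^2}+\cO(\eta).
\end{equation}
We impose the \emph{sign condition}
\begin{equation}\label{eq:sign}
R\,\kk(t,a_*)\ge-1/K\qquad\text{for all }t .
\end{equation}
Then $R\kk\ge-2/K$ in the box. Since $-\ell\le f'\le1$ and $\ell R|\kk|\le1/K$, we obtain $H\le\bar H+3/K$ everywhere.

\subsection{Fingers}
For fingers there is no such pointwise bound. Let $\cT=\{|x|\le2\ell,\ |y-3\ell|\le2\ell\}$.

\begin{lem}[\bf The shear controls the pressure]\label{lem:key}
For fingers with $\log k\le M$, every variation $w$ of $X^a$ satisfies
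\[
\Big|\iint_{\cT}\hat\kk\,\frac{(w\cdot\hat\zeta)^2}{|\hat\zeta|^2}\,da\,dt\Big|\les M^{-6}\iint_{\cT}|w_t|^2\,da\,dt .
\]
\end{lem}

\begin{proof}
We may assume that $w$ is smooth, and consider $t\ge0$. In this proof, subscripts $x,y$ denote derivatives in the mixed coordinates, taken after setting $\theta=y/\e$.

\smallskip
\emph{Step 1. The stream function.}
Put $\tau_1=M^2A^{-1/2}$. By \eqref{eq:rate}, Lemma \ref{lem:ode}(b) and \eqref{eq:b}, we have $b,b_t,\hat\kk=\cO(\eta)$ for $t\le1-\tau_1$. So we work on $[1-2\tau_1,1]$, where
\begin{equation}\label{eq:short}
\|w\|_{L^2}\le2\tau_1\|w_t\|_{L^2}.
\end{equation}
The field $w_0=F^{-1}w$ is symmetric and divergence free, so it has a stream function $\psi$. In mixed coordinates,
\[
w=J^{-1}\big(\psi_yX^\flat_x-\psi_xX^\flat_y\big),\qquad w\cdot\hat\zeta=-\psi_x/J,\qquad da=J\,dx\,dy\,d\varphi .
\]
The frame $J^{-1}(X^\flat_x,X^\flat_y)$ equals $\bar F(\pa_x,\pa_y)+\cO(\eta)$ in $C^2_t$. Definition \ref{def:level} and the choice of coordinates therefore give
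\begin{equation}\label{eq:psi}
|\na\psi|\les|w|,\qquad |D_t\na\psi|\les|w_t|+\sqrt A\,|w|.
\end{equation}
We have to estimate $\int\cG\psi_x^2\,dx\,dy\,dt$, where $\cG=\hat\kk/(J|\hat\zeta|^2)$.

\smallskip
\emph{Step 2. Two representations of $\cG$.}
Differentiating \eqref{eq:Xi} in time gives $U_y=b_t/J$. By \eqref{eq:hess} and \eqref{eq:b},
\begin{equation}\label{eq:rep1}
\cG=\Omega\,U_y+\cO(\eta),\qquad U_y=\e^{-1}f'(\theta)\,\varpi+\cO(\eta),
\end{equation}
where
\[
\Omega=|\hat\zeta|^{-2}\Big(2\hat\zeta\cdot\hat F_tv+\frac{\hat\lam}{\hat\lam_t}(v\cdot\na g)(\na W\cdot\hat\zeta)\Big),\qquad \varpi=\eta\,\big(\chi(x_1,y)+k^{-1}\big)\frac{\hat\lam_t}{J}>0 .
\]
We evaluate the profiles $\Omega$ and $\varpi$ at the parameter value $\e=0$. This changes \eqref{eq:rep1} only by $\cO(\eta)$. By Lemma \ref{lem:WKB} they are then functions of $(t,x,y)$ and $\varsigma=f(\theta)$. The first derivatives of $\log\varpi$ in these variables are $\cO(1)$. This follows from Lemma \ref{lem:ode}(b), \eqref{eq:rate}, and $|\na\chi_0|\les(\log k)^2(\chi_0+k^{-1})$.

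We have $\Omega=\bar\Omega+\cO(\eta)$ together with its derivatives (at most one in time), where $\bar\Omega$ is the same expression for $\bar X$. Since $\zeta(1,a_*)\perp e_r$, Definition \ref{def:level} gives $|\na W\cdot\zeta|\les\delta$. The Riccati equation gives $|\pa_t(\lam_t/\lam)|\les A$. With $\omega=\delta\sqrt A\ge1$, we conclude that
\[
|\bar\Omega|+A^{-1/2}|\pa_t\bar\Omega|+\ell|\na\bar\Omega|\les\omega .
\]

Let $\varsigma_0=f(0)$ and define
\[
m(t,x,y,\varsigma)=\int_{\varsigma_0}^{\varsigma}\Omega\varpi\,d\varsigma'\Big/\int_{\varsigma_0}^{\varsigma}\varpi\,d\varsigma' .
\]
This is an average of $\Omega$ against a weight whose logarithmic derivatives are $\cO(1)$. Hence $m=\bar\Omega+\cO(\eta)$ in $C^1$.

Fix one period $\mathcal C=\{|x|\le2\ell,\ 2\pi j\le y/\e\le2\pi(j+1)\}$ that meets $\supp\chi$. Call \emph{plateau} the part near its two ends where $f=\varsigma_0$. Fix $y'$ in the plateau. For $U$ and $\psi$, a prime denotes the value at $(t,x,y')$, and $D_t'=\pa_t+U'\pa_x$. Integrating \eqref{eq:rep1} from $y'$ gives $U-U'=\int_{\varsigma_0}^\varsigma\varpi\,d\varsigma'+\cO(\e\eta)$. Therefore
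\begin{equation}\label{eq:rep2}
\pa_y\big(m\,(U-U')\big)=\e^{-1}f'\,\Omega\varpi+\cO(\eta)=\cG+\cO(\eta).
\end{equation}

Now multiply $\Omega$ and $m$ by cutoffs, so that they vanish near $\pa\mathcal C$ and near $t=1-2\tau_1$. We let the cutoffs vary only on the plateau, in $|x|>\ell$, and in $t<1-\tau_1$. In those regions $U_y=\cO(\eta)$ and $U-U'=\cO(\e\eta)$, so the first formula in \eqref{eq:rep1} and the formula for $\cG$ in \eqref{eq:rep2} remain true. We now have
\begin{equation}\label{eq:coef}
|\Omega|+\ell|\Omega_x|+\e|\Omega_y|+\e\ell|\Omega_{xy}|+|m|+A^{-1/2}|D_t'm|\les\omega,\qquad |U_x|\le1 .
\end{equation}

\smallskip
\emph{Step 3. Integration by parts in one period.}
Integrals and $L^2$ norms are now over $[1-2\tau_1,1]\times\mathcal C$. Put
\[
\mathfrak a=\|\na\psi\|+\|\psi'_x\|,\qquad \mathfrak c=\|D_t\na\psi\|+\|D_t'\psi'_x\|+\sqrt A\,\mathfrak a,\qquad \phi=\psi-\psi' .
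\]
Then $\|\phi\|\les\e\mathfrak a$. Split $\psi_x^2=\psi_x\phi_x+\psi_x\psi_x'$. Use \eqref{eq:rep1} for the first part and \eqref{eq:rep2} for the second. Up to $\cO(\eta)\mathfrak a^2$, the integral $\int\cG\psi_x^2$ equals $T_1+T_2$, where
\[
T_1=\int\Omega\,U_y\psi_x\,\phi_x,\qquad T_2=-\int m\,(U-U')\,\psi_{xy}\,\psi'_x .
\]

Let $\dot\psi=D_t\psi$. Then
\[
U_y\psi_x=\dot\psi_y-D_t\psi_y,\qquad \dot\psi_x=D_t\psi_x+U_x\psi_x ,
\]
so $\|\dot\psi_x\|\les\mathfrak c$. In the part $\ell\le x\le2\ell$ of the period, $U=0$, and both derivatives of $\dot\psi$ are bounded in $L^2$ by $\mathfrak c$. The Poincar\'e inequality there, followed by integration in $x$, gives $\|\dot\psi-c_0(t)\|\les\ell\mathfrak c$ for some function $c_0(t)$. Since $\Omega$ vanishes near $\pa\mathcal C$,
\[
T_1=\int(\Omega\phi)_y\,\dot\psi_x+\int(\Omega_x\phi)_y\,(\dot\psi-c_0)-\int\Omega\,\phi_x\,D_t\psi_y .
\]
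By \eqref{eq:coef}, $|T_1|\les\omega\mathfrak a\mathfrak c$.

For $T_2$, write $(U-U')\psi_{xy}=D_t\psi_y-D_t'\psi_y$ and move $D_t'$ to the other factors:
\[
T_2=-\int m\,\psi'_x\,D_t\psi_y-\int\psi_y\,(D_t'+U'_x)(m\,\psi'_x).
\]
There is no boundary term, because of the cutoffs and because $\na\psi=0$ at $t=1$. By \eqref{eq:coef}, $|T_2|\les\omega\mathfrak a\mathfrak c$.

Finally, average over $y'$ in the plateau. The plateau is a fixed fraction of the period, so the mean squares of the primed norms are bounded by the squares of the unprimed ones. Sum over the periods and use \eqref{eq:psi} and \eqref{eq:short}. We obtain
\[
\Big|\int\cG\psi_x^2\Big|\les\delta\sqrt A\,\|w\|\big(\|w_t\|+\sqrt A\|w\|\big)\les\delta M^4\|w_t\|^2=M^{-6}\|w_t\|^2 . \qedhere
\]
\end{proof}

\subsection{Adding a wave to an exact solution}

\begin{prop}\label{prop:add}
For every $q\ge4$ the following holds when $K$ is large enough. Let $\log k=(\log K)^3$. Let $\bar X$ be a solution of size $K$ and margin $h\le\frac12$. Consider a spike that satisfies \eqref{eq:gain} and \eqref{eq:sign}, or fingers with $\log k\le M$. Then there is a solution $X$ of size $k$ such that
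\begin{equation}\label{eq:close}
\|X-\bar X\|_{C^2L^\infty}+\|X-\bar X\|_{C^2([0,\inf\mathcal I];H^q)}\le K^{-4}.
\end{equation}

\emph{(i)} For a spike, $X$ has margin $h+5/K$ and depends continuously on $(\bar X,R)$. At $a_*$ we have $F=\bar F(I+R\lam\,v\otimes n)+O(K^{-4})$ in $C^2_t$.

\emph{(ii)} For fingers, $X$ has margin $h+CM^{-6}$. At $a_*$ we have $F=\bar F+O(K^{-4})$ in $C^2_t$. If $t\in[1-A^{-1/2},1]$ and $X'$ is a volume-preserving diffeomorphism with $|X'-X(t)|\le k^{-3}$, then
\begin{equation}\label{eq:rough}
\|\Gamma_0\circ X'^{-1}\|_{W^{s,1}(B_2)}\gtrsim_s k^{s-2/q},\qquad 0<s\le1 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Margin.} Outside $N_K$, the matrices $F,H$ of $X^a$ differ from $\bar F,\bar H$ by $\cO(\eta)$, and so do the time derivatives of $F$. By \eqref{eq:poin}, the integral inequality on $N_K^c$ persists with $h+\cO(\eta)$. For a spike, $H\le h+3/K$ on $N_K$. For fingers, $H\le h+\cO(\eta)$ on $N_K\setminus\cT$, and this set contains $N_k$. On $\cT$ we use \eqref{eq:hess} and Lemma \ref{lem:key}. Together with \eqref{eq:poin} on $N_K\setminus N_k$, this shows that $X^a$ has margin $h+4/K$ or $h+CM^{-6}$ relative to $k$.

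\emph{Correction.} By \eqref{eq:res}, Lemma \ref{lem:corr} applies with $\Lambda$ an absolute power of $k$. Taking $N$ large depending on $q$, we make $\|X-X^a\|_{C^2H^4}$ smaller than any prescribed power of $1/k$. The margin then changes by at most $1/k$. The formulas at $a_*$ follow from \eqref{eq:spike} and Lemma \ref{lem:hess}. All operations are continuous in $(\bar X,R)$.

\emph{Size.} We have $X(1)=\bar X(1)\circ\Phi(1)$, and $\Phi(1)$ is determined by $\Psi_0(1)=\eta R\chi\pa_\theta^{-1}f$. Since $R\le k$, $1/\ell\le k$ and $J\ge\frac12$,
\[
\|X(1)-\id\|_{C^s}\le k^{C_s}\big(1+\|\bar X(1)-\id\|_{C^s}\big),
\]
with $C_s$ independent of the exponents in Definition \ref{def:main}. As $K^2\le k$, any $d_s\ge2C_s+2$ is propagated. Fix such $d_s$, large enough for the initial solution in Section \ref{sec:base}. Then \eqref{eq:reg} determines absolute exponents $c_s$ for which $X$, and that initial solution, have the required size. The choice is not circular, because the $c_s$ affect only $\ell$ and the threshold for $K$.

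\emph{Closeness.} We have $X^a-\bar X=\cO(\eta)$ in $C^2L^\infty$. For $0\le t\le\inf\mathcal I$, the weight satisfies $\rho\le\exp(-(\log k)^2)$, so $X^a-\bar X=\cO(\eta^2)$ in $C^2H^q$ on that interval. The difference $X-X^a$ is bounded by $k^{C_q}$ in $C^2H^{2q}$, with $C_q$ independent of $N$. By interpolation it is at most $k^{-4}$ in $C^2H^q$ when $N$ is large. This proves \eqref{eq:close}.

\emph{Roughness.} Let $(x,y^*)=\Phi(a)$, and define a test function by $\Theta(Y(t,x,y^*))=\chi(x,y^*)f(y^*/\e)$. Since $y^*/\e=\theta+\cO(\eta)$,
\[
\Gamma_0(a)=\Gamma_0(x,y^*)-\eta\lam\chi\,f(y^*/\e)\,\pa_x\Gamma_0+\cO(\eta^2).
\]
Pair this with $\chi f$. The first term contributes $\cO(\e^2)$, after two integrations by parts. In the second, $\lam\gtrsim1$ by \eqref{eq:rate}, and $-\pa_x\Gamma_0=-v\cdot\na g/(2\Gamma_0)\ge1$. Replacing $X^a(t)$ by $X'$ costs $\cO(\e^2)$. So $\Gamma'=\Gamma_0\circ X'^{-1}$ satisfies
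\[
\int\Gamma'\,\Theta\gtrsim\eta\ell^2 .
\]
Because $f$ has mean zero, $\Theta=\dv\Theta_1+\Theta_2$ with $\Theta_1,\Theta_2=\cO(\e)$ supported in $B_{3/2}$. Split $\Gamma'$ into its mollification at scale $\e$ and a remainder. This gives $|\int\Gamma'\Theta|\les_s\e^sK^C\|\Gamma'\|_{W^{s,1}(B_2)}$. Since $\ell^{2}K^{-C}\ge\eta$, we obtain \eqref{eq:rough}.
\end{proof}

\section{Construction of the cascade and loss of regularity}\label{sec:cascade}

Fix a large $A_0$, and put
\begin{equation}\label{eq:seq}
A_{j+1}=A_j^{81},\qquad \log K_0=A_0^{1/8100},\qquad \log K_{i+1}=(\log K_i)^3 .
\end{equation}
Then $\log K_{4j+4}=A_j^{1/100}=M_j$, and $K_{4j}$ is larger than any fixed power of $A_j$. We construct solutions $X_i$ of size $K_i$ such that $X_{4j}$ has level $A_j$. At step $i$ we use Proposition \ref{prop:add} with $q=q_i$, where $q_i\to\infty$ so slowly that $K_i$ is large enough. The increments of the margin and the bounds in \eqref{eq:close} are summable, with small sums. So the conditions $h\le\frac12$ and $|X-\id|+|X_t|\le\frac1{10}$ hold throughout.

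\subsection{The initial solution}\label{sec:base}
Let $\chi_1\in C_c^\infty(-\frac14,\frac14)$, with $0\le\chi_1\le1$ and $\chi_1=1$ near $0$. For a small absolute constant $c_\circ$ and for $\e_0=A_0^{-C}$, put
\[
\Gamma_0=\Gamma_*(r)\chi_1(\e_0z),\qquad \Gamma_*(r)=c_\circ\chi_1(r-1)\Big(1-\frac12\tanh\frac{A_0(r-1)}{c_\circ^2}\Big).
\]
Then $\na g(a_*)=-A_0e_r$ and $\pa_rg\les c_\circ^2$. For $X^a=\id$ we have $H=\na g\otimes\na W\le\frac18$. With $E(r)=-\int_r^\infty\Gamma_*^2W'\,dr$,
\[
g\na W=\na\big(E\,\chi_1^2(\e_0z)\big)-\e_0E\,(\chi_1^2)'(\e_0z)\,e_z .
\]
Hence $\|\cF(\id)\|_{C^0H^5}\les A_0^5\e_0^{1/2}$. For $C$ large, Lemma \ref{lem:corr} with $\Lambda=A_0^{11}$ gives a solution $X_0$ with $X_0(1)=\id$ and $\|X_0-\id\|_{C^2H^4}\le A_0^{-10}$. It has size $K_0$, margin $\frac14$ and level $A_0$.

\subsection{From one level to the next}

\begin{prop}\label{prop:step}
Suppose that $X_{4j}$ has level $A=A_j$, and let $X_{4j+1}$ be obtained from it by adding fingers. Then three spikes can be added so that $X_{4j+4}$ has level $A_+=A^{81}$.
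\end{prop}

\begin{proof}
All quantities are evaluated at $a_*$, and $o(1)$ refers to $A\to\infty$. The errors $O(K^{-4})$ in Proposition \ref{prop:add} are smaller than any power of $1/A$. We call such errors negligible.

\smallskip
\emph{Scaled variables.} Let $F_*$ be the value of $\na X_{4j}$ at $(1,a_*)$, and let $\Sigma=\operatorname{diag}(1,M^{-2})$. Put
\[
\sfs=M^{-2}\sqrt A\,(t-1),\qquad \tilde G=\Sigma^{-1}FF_*^{-1}\Sigma,\qquad \tilde v=\Sigma^{-1}F_*v,\qquad \tilde n=\Sigma F_*^{-T}n .
\]
The interval $[1-\tau,1]$ becomes $[-L,0]$ with $L=M^8$. Primes now denote $\pa_\sfs$. Let $\tilde G_i$ be the matrix after $i$ spikes. Only the product $R\lam\,v\otimes n$ matters, so we do not normalize $\tilde v,\tilde n$, and we include the amplitude in $\lam_i$. The normalized amplitudes will be bounded by powers of $A$, hence by $K$. Up to negligible errors in $C^2$,
\[
\tilde G_i=\tilde G_{i-1}(I+\lam_i\,\tilde v_i\otimes\tilde n_i),
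\]
and on $[-L,0]$ we have $\tilde G_0=I+O(M^{-8})$, $\tilde G_0'=O(M^{-6})$ and $\tilde G_0''=O(M^{-4})$. For a spike with $|\tilde v|\les1$ on the background $\tilde G$, equations \eqref{eq:L} and \eqref{eq:k} become
\begin{gather}
(\sP\lam')'=\sQ\lam,\qquad \sP=(\tilde G\tilde v)_1^2+M^{-4}(\tilde G\tilde v)_2^2,\qquad \sQ=\sigma\,(\tilde G\tilde v)_2,\label{eq:sODE}\\
A^{-1}\kk=2M^{-4}\lam'\,\tilde\zeta\cdot\tilde G'\tilde v-\sigma\lam\,\tilde\zeta_2,\qquad \tilde\zeta=\tilde G^{-T}\tilde n ,\label{eq:sk}
\end{gather}
where $\sigma(\sfs)=\tilde v\cdot e_2+O(M^{-8})$. The function $\kappa=\sP\lam'/\lam$ does not depend on the amplitude and solves $\kappa'=\sQ-\kappa^2/\sP$. By Lemma \ref{lem:ode}(b), $\lam'/\lam\ge-o(1)$ at $\sfs=-L$.

For each spike we will find $\lam_i(-L/2)\les\exp(-L/4)\lam_i(0)$. Since $\log K\le M$, Lemma \ref{lem:ode}(b) then shows that $\lam_i$ is $O(\exp(-M^7))$ in $C^2$ for $0\le t\le1-\tau/2$. This has two consequences. First, \eqref{eq:sign} needs to be checked only on $[-L/2,0]$. Second, \eqref{eq:Hlevel} still holds on $\mathcal I=[1-\tau,1-\tau/2]$ when the next spike is added. The directions below satisfy $|e\cdot e_2|\ge M^{-2}(1-o(1))$ on $\mathcal I$. So \eqref{eq:gain} holds with $\gamma=M^{-2}\sqrt A/2$, since $\gamma|\mathcal I|=L/4$.

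Let $\alpha\in[\frac12,\alpha_+]$, where the absolute constant $\alpha_+$ is fixed below.

\smallskip
\emph{First spike: a short, fast tilt.} Take
\[
\tilde v_1=(M^{-1},1),\qquad \tilde n_1=(1,-M^{-1}),\qquad \lam_1(0)=\frac{2\alpha-1}{2\alpha+1}\ge0 .
\]
Here $\sP=M^{-2}(1+o(1))$ and $\sQ=1+o(1)$. By Lemma \ref{lem:ode}(c), $\lam_1'=M(1+o(1))\lam_1$ on $[-L/2,0]$. In particular $\int_{-L}^0\lam_1\,d\sfs\les M^{-1}$. By \eqref{eq:sk}, $A^{-1}\kk=M^{-1}\lam_1(1+o(1))\ge0$.

\smallskip
\emph{Second spike: a slow tilt in the opposite direction.} Take
\[
\tilde v_2=(1,-1),\qquad \tilde n_2=(1,1),\qquad \lam_2(0)=\alpha .
\]
Here $\sP=1+O(M^{-1})$ and $\sQ=1+O(\lam_1)+o(1)$. Since $\int\lam_1=o(1)$, the Riccati equation gives $\lam_2'/\lam_2=1+o(1)$ on $[-L/2,0]$. Also $\tilde\zeta\cdot e_2=1+o(1)$ and $|\tilde G_1'|\les M$. Hence $A^{-1}\kk=\lam_2(1+o(1))\ge0$. From \eqref{eq:sODE} we also get
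\begin{equation}\label{eq:G2}
|\tilde G_2|+|\tilde G_2^{-1}|+M^{-1}|\tilde G_2'|+M^{-2}|\tilde G_2''|\les1 .
\end{equation}

\smallskip
\emph{Third spike: the new layer.} Take $\tilde v_3=(1+2\alpha)\tilde G_2(0)^{-1}e_1$, and let $\tilde n_3$ be its rotation by $-\pi/2$. The value of $\lam_1(0)$ was chosen so that
\[
\tilde v_3=(1,1)+O(M^{-1}),\qquad \tilde G_2\tilde v_3=\big(1+2\lam_2,\ 1-2\lam_2+\lam_1(1+2\lam_2)\big)+O(M^{-1}).
\]
Put $\xi=2\alpha\exp\sfs$. As $A\to\infty$, the Riccati equation tends to
\begin{equation}\label{eq:ric}
\xi\,\frac{d\kappa_\infty}{d\xi}=1-\xi-\frac{\kappa_\infty^2}{(1+\xi)^2},\qquad \kappa_\infty\to1\ \text{ as }\xi\to0 .
\end{equation}
Its solution is positive for $\xi\le1$. Since $d\kappa_\infty/d\xi\le(1-\xi)/\xi$, it has a first zero $\xi_0>1$, where it changes sign. Fix $2\alpha_+$ slightly larger than $\xi_0$, so that $\kappa_\infty$ is finite on $(0,2\alpha_+]$ and negative at $2\alpha_+$.

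We claim that $\kappa_3=\kappa_\infty+o(1)$ uniformly on $[-L/2,0]$ and in $\alpha$. For $\sfs\le-\sfs_0$, the coefficients $\sP,\sQ$ equal $1+O(\exp(-\sfs_0/2))+o(1)$. So $\kappa_3$ is close to $1$ on $[-L/2,-\sfs_0]$, by Lemma \ref{lem:ode}(c). On $[-\sfs_0,0]$ the coefficients converge in $L^1$, and we use continuous dependence. Perturbations contract while $\kappa$ is near $1$, so the constant in this step does not depend on $\sfs_0$. Letting $\sfs_0\to\infty$ proves the claim.

In particular $|\lam_3'|\les\lam_3$ on $[-L/2,0]$, and $\lam_3(-L/2)\les\exp(-L/4)\lam_3(0)$. Moreover $\tilde\zeta\cdot e_2=-(1+2\lam_2)+o(1)$. By \eqref{eq:sk} and \eqref{eq:G2}, $\kk\ge0$ for every positive amplitude.

The number $\kappa_3(0)$ is continuous in $\alpha$, by Proposition \ref{prop:add}(i). It is positive at $\alpha=\frac12$ and negative at $\alpha=\alpha_+$. We fix $\alpha$ so that it vanishes. Then
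\begin{equation}\label{eq:double}
\lam_3'(0)=0,\qquad \sQ(0)=0,
\end{equation}
where the second identity holds because $\tilde G_2(0)\tilde v_3\parallel e_1$.

\smallskip
\emph{The new level.} At $\sfs=0$ the vector $\tilde\zeta$ is parallel to $e_2$. So the vector $\mathbf g$ of Definition \ref{def:level} becomes
\[
\mathbf g_+=O(AM^2)-\lam_3(0)\,A\,(1+2\alpha+o(1))\,e_2 .
\]
The factor in parentheses does not depend on $\lam_3(0)$. Choose $\lam_3(0)\le A_+$ so that the second term is $-A_+e_2$. Then $|\mathbf g_++A_+e_2|\le A_+^{9/10}$. The new matrix $F(1)$ is bounded by $CM^2A_+A^2\le A_+^2$.

Let $1-t\le A_+^{-2/5}$. By \eqref{eq:G2} and \eqref{eq:double}, $|\sQ|\les M|\sfs|$. Integrating \eqref{eq:sODE} from $\sfs=0$, we find
\[
|\pa_t^i(\lam_3-\lam_3|_{\sfs=0})|\les A^2A_+(1-t)^{3-i},\qquad i\le2 .
\]
Up to negligible errors, the new matrix $G$ is
\[
G_+=\Sigma\,\tilde G_2(\sfs)\big(I+(\lam_3-\lam_3|_{\sfs=0})\,\tilde v_3\otimes\tilde n_3\big)\tilde G_2(0)^{-1}\Sigma^{-1}.
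\]
Therefore $A_+^{-i/2}|\pa_t^i(G_+-I)|\les A^3A_+^{-1/5}\ll A_+^{-1/10}$ for $i\le2$. The new solution has level $A_+$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:euler}}
The waves added at level $A_j$ have $\inf\mathcal I=1-A_j^{-2/5}\to1$, and $q_i\to\infty$. By \eqref{eq:close}, $X_i-\id$ converges in $C^2([0,T];H^s)$ for all $T<1$ and all $s$, and also in $C^2L^\infty$. The limit $X$ preserves volume and satisfies $\cF(X)=0$ on $[0,1)$. It defines a smooth Euler solution $\uu$ with
\[
\uu(0)=r^{-1}\Gamma_{\rm in}e_\varphi,\qquad \Gamma_{\rm in}=\Gamma_0\circ X(0)^{-1}\in C_c^\infty(\{r>\tfrac12\}).
\]
Smooth solutions are unique, so this is the solution with these data. It is bounded, because $|X_t|\le\frac1{10}$ and $|\Gamma/r|\le2$.

Let $k=K_{4j+1}$ be the frequency of the fingers at level $A_j$. By \eqref{eq:close}, $|X-X_{4j+1}|\le2k^{-4}$. Since $\Gamma=x_1u_2-x_2u_1$ in Cartesian coordinates, \eqref{eq:rough} gives, for $0<s\le1$,
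\[
\int_0^1\|\uu(t)\|_{W^{s,1}(B_2)}\,dt\gtrsim_s A_j^{-1/2}\,k^{\,s-2/q_{4j}} .
\]
The right side tends to infinity with $j$. This proves \eqref{eq:loss}. \qed

\section{Quasi-anomalous dissipation}\label{sec:NS}

\begin{proof}[Proof of Theorem \ref{thm:NS}]
Given a small $\nu$, choose $j$ so that
\[
(\log K_{4j})^3\le\tfrac13\log(1/\nu)<(\log K_{4j+4})^3=M_j^3 .
\]
Let $\bar X=X_{4j}$, $K=K_{4j}$ and $A=A_j$. Let $q=q(j)\to\infty$ slowly, and define $\e$ and $\eta$ by
\[
\nu=\e^2\eta,\qquad \eta=\e^{1/q}.
\]
Then $(\log K)^3\le\log(1/\e)\le M_j^4$, so fingers of width $\e$ satisfy \eqref{eq:gain}.

We repeat the proof of Lemma \ref{lem:WKB} for the viscous system \eqref{eq:axi} on $[0,1]$. All sources are extended evenly in $t$. The angular momentum is no longer transported, so we write it as $\Gamma=\Gamma_0\circ\Xi+\Gamma_1$, with a new unknown profile $\Gamma_1$ that vanishes at $t=0$. The profile $\beta$ becomes
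\[
\beta=(\na X^\flat)^T\big(D_t^2X^\flat-\Gamma^2\,\na W(X^\flat)-\nu\Delta\,D_tX^\flat\big),
\]
and there is a third residual, $D_t\Gamma_1-\nu(\Delta-\frac2r\pa_r)\Gamma$. Here $\Delta$ and $\pa_r$ are Eulerian derivatives.

On profiles, $\e$ times the Eulerian gradient is $(\na X^\flat)^{-T}(\e\na+n\,\pa_\theta)$, which contains no negative power of $\e$. Each viscous term is therefore $\eta$ times a smooth function of the unknowns and their derivatives. At most one time derivative occurs, and the value at zero is $\cO(\nu)$. So the viscous terms have the mapping properties of $\mathcal R_1,\mathcal R_2$. The third equation has the form $\pa_t\Gamma_1+\mathcal R_3=0$, and integration from $t=0$ preserves the classes $\mathcal A^i$ because $\rho$ is nondecreasing on $[0,1]$. The unknown $\Gamma_1$ enters $\beta$ linearly at leading order, so at each step we update $\Gamma_1$ first and then apply \eqref{eq:iter}. After $N$ steps,
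\[
Z,\ \Psi-\Psi_0,\ \Gamma_1\in\mathcal A^2,
\]
all three residuals lie in $\mathcal A^N$, and $\supp\Gamma_1\subset\supp\Gamma_0$.

Define
\[
\uu^\nu=\PP\big(X^a_t\circ(X^a)^{-1}\big)+r^{-1}\,\Gamma\circ(X^\flat)^{-1}\,e_\varphi .
\]
By \eqref{eq:det} and the Piola identity, the projection changes the first term by at most $\e^{-C_q}\eta^N$ in $C^1H^{q+2}$. As in the proof of \eqref{eq:res}, $\uu^\nu$ solves \eqref{eq:NS} with a force bounded by $\e^{-C_q}\eta^N$ in $C^0H^q$. Here $C_q$ does not depend on $N$. For $N$ large depending on $q$, this bound is at most $\nu^q$.

The solutions are uniformly bounded. At $t=0$ we have $X^a_t=0$ and $\Gamma_1=0$, and $\|X^a(0)-\bar X(0)\|_{H^q}\le K^{-4}$ as in \eqref{eq:close}. Hence $\uu_0^\nu\in C_c^\infty$, and $\uu_0^\nu\to\uu_0$ in every $H^s$.

Since $\Gamma_1=\cO(\eta^2)$, the proof of \eqref{eq:rough} applies without change. It gives
\[
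\|\uu^\nu(t)\|_{W^{s,1}(B_2)}\gtrsim_s\e^{2/q-s}\qquad\text{for } 1-A^{-1/2}\le t\le1,\quad 0<s\le1 .
\]
This proves the last assertion of the theorem. Taking $s=1$ and using the boundedness of $\uu^\nu$, we obtain
\[
\mathcal D_\nu\gtrsim\e^{2+1/q}\,A^{-1/2}\,\e^{4/q-2}\ge\e^{6/q}\ge\nu^{3/q}.
\]
Since $q\to\infty$ as $\nu\to0$, this proves \eqref{eq:diss}.
\end{proof}

\end{document}
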